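\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Cp}{cap}

\begin{document}
\title{H\"older Estimates for the Two-Phase Stefan Problem\\ with Anomalous Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The temperature in the non-local two-phase Stefan problem of order $\al$, with a kernel measurable in space and time, is known to have a logarithmic modulus of continuity. We prove that it satisfies a H\"older estimate between any two points of opposite phases, that it has finite $q$-variation in time at every point, and that it is H\"older continuous at every point outside a set of parabolic dimension at most $n-\al$. This dimension is optimal. All solutions are H\"older continuous in space at almost every time if and only if $n<2\al$.
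\end{abstract}

\section{Introduction}

We are concerned with bounded weak solutions of
\begin{equation}\label{eq}
\partial_t\beta(u)\ni Lu\quad\text{in }Q:=\Omega\times(0,T),\qquad
Lu(x,t)=\int_{\R^n}(u(y,t)-u(x,t))K(x,y,t)\,dy,
\end{equation}
where $\Omega\subset\R^n$ is open, $0<\al<2$, and $K$ is measurable, symmetric in $x$ and $y$, and satisfies
\[
\frac{\one_{\{|x-y|\le2\}}}{\Lambda|x-y|^{n+\al}}\le K(x,y,t)\le\frac{\Lambda}{|x-y|^{n+\al}}.
\]
Two situations are considered:
\begin{itemize}
\item[(i)] $\beta=\beta_0+\ell\sign$, with $\ell\ge0$, $\sign0=[-1,1]$, and $\beta_0$ Lipschitz, $\beta_0(0)=0$, $0<c_1\le\beta_0'\le c_2$;
\item[(ii)] $\beta$ is any maximal monotone graph defined on $\R$ such that $\beta-c_1\mathrm{id}$ is monotone for some $c_1>0$, and $K$ does not depend on $t$.
\end{itemize}
Case (i) is the two-phase Stefan problem and is our main subject. Case (ii) includes porous media and any number of phase changes.

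Athanasopoulos, Caffarelli and Milakis \cite{ACM} proved that the temperature $u$ in the Stefan problem is continuous, with a small negative power of $|\log r|$ as modulus. Our main result (Theorem \ref{main}) gives estimates of H\"older type with no further assumption on $K$ or on the data. In case (i), $u$ is H\"older continuous across the two phases, $t\mapsto u(x,t)$ has finite $q$-variation for every $x$, and locally
\begin{equation}\label{intro}
\iint\Big(\osc_{Q_r(x,t)}u\Big)^q\,dx\,dt\le Cr^{2\al}
\end{equation}
for a universal $q$. If $n<\al$, it follows that $u$ is locally H\"older continuous. If $n\ge\al$, the points where $u$ satisfies no H\"older condition have parabolic dimension at most $n-\al$, and the times at which $u(\cdot,t)$ is not locally H\"older continuous have dimension at most $\min\{1,n/\al-1\}$. For every $n>\al$ both bounds are attained, already for the fractional Laplacian with zero exterior data (Theorem \ref{sharp}). Estimate \eqref{intro} and its consequences hold in case (ii) too. We do not know whether they hold when $\beta$ is arbitrary and, at the same time, $K$ is only measurable in $t$.

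Definitions and the linear theory are collected in \S\ref{prel}. In \S\ref{princ} we show that a subsolution which exceeds $\de$ at a point is almost constant at all but $O(\log\frac1\de)$ dyadic scales. In \S\ref{sep} we deduce that around a point where $u>\de$ there is a cylinder, of size a power of $\de$, in which nothing freezes. In \S\ref{decay} we count the small cylinders where the oscillation exceeds $\de$. Each of them uses up part of two monotone quantities: the latent heat at a point, and a capacity of the ice that is left. The main theorem follows in \S\ref{hold} and the examples in \S\ref{opt}. Two iteration lemmas are proved in the Appendix.

For the Laplacian, continuity goes back to \cite{CE} among others. A logarithmic modulus is in \cite{BKU}, and H\"older continuity for the $p$-Laplacian with $p>\max\{n,2\}$ is in \cite{GLU}. The fractional Laplacian was treated by extension in \cite{AC}, and self-similar solutions are studied in \cite{TEV}. The works closest to ours are \cite{ACM} and \cite{KLP}; the latter obtains logarithmic moduli, up to the boundary, for measurable kernels of fractional $p$-Laplace type. In the related parabolic obstacle problem, H\"older continuity of the time derivative was proved in \cite{CF} for the fractional Laplacian with smooth data, and in \cite{ACM2} near points where the contact set has positive density. The dimension bounds of \cite{FRS,CCT} concern a different set, the singular part of the free boundary in one-phase problems with constant coefficients.

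Several of our tools are borrowed. Lemmas \ref{principal} and \ref{minlemma} are modelled on Caffarelli's monotonicity formula \cite{C} and on Wiener-type estimates. The interaction term between the two phases is the ``good term'' of \cite{CCV}. The logarithmic test function is Moser's. The description of capacity by a network on the dyadic tree comes from \cite{BP}.

\section{Preliminaries}\label{prel}

Suppressing the dependence on $t$, put
\[
\E(g,\eta)=\frac12\iint(g(x)-g(y))(\eta(x)-\eta(y))K\,dx\,dy,\qquad
\Gamma(g)(x)=\int(g(x)-g(y))^2K\,dy.
\]
A \emph{bounded weak solution} is a function $u\in L^\infty(\R^n\times(0,T))\cap L^2_{loc}(0,T;H^{\al/2}_{loc}(\Omega))$ such that, for some measurable $v\in\beta(u)$,
\[
\iint v\,\partial_t\eta\,dx\,dt=\int\E(u,\eta)\,dt\qquad\text{for all }\eta\in C_c^\infty(Q).
\]
Other equations and inequalities are understood in the same way. Initial and exterior data play no role in our estimates.

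\medskip\noindent\textbf{Notation.} We write $z=(x,t)$ and
\[
d(z,z')=\max\{|x-x'|,|t-t'|^{1/\al}\},\qquad Q_r(z)=B_r(x)\times(t-r^\al,t+r^\al),\qquad Q_r=Q_r(0).
\]
Note that the cylinders extend in both directions of time. Parabolic dimension is Hausdorff dimension computed with these cylinders. We fix $\kappa=\max\{4,2^{1/\al}\}$, so that $z'\in Q_r(z)$ implies $Q_r(z)\subset Q_{\kappa r}(z')$. Suprema and oscillations are essential ones, $g_A=\fint_Ag$, and
$[g]_A^2=\iint_{A\times A}(g(x)-g(y))^2|x-y|^{-n-\al}$. Universal constants, denoted by $c,C,N$, depend only on $n,\al,\Lambda,c_1,c_2$. Throughout, $0<\de\le\frac12$, so that constants can be absorbed in powers $\de^{-N}$.

\medskip\noindent\textbf{Normalization.} After a dilation about a point of $Q$, the equation holds in $B_4\times(-4,4)$. In case (i) we take $\beta_0(u)$ as the new unknown. This multiplies $K$ by the symmetric factor $(u(x)-u(y))/(\beta_0(u(x))-\beta_0(u(y)))\in[1/c_2,1/c_1]$, defined as $1/c_1$ where $u(x)=u(y)$. We then divide $u$ and $v$ by a large constant and add $\one_{\{|x-y|>2\}}|x-y|^{-n-\al}$ to the kernel. Thus in \S\S\ref{princ}--\ref{decay} we may assume
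\begin{equation}\label{norm}
K\asymp|x-y|^{-n-\al},\qquad\partial_tv=Lu+f\ \text{ in }B_4\times(-4,4),\qquad|u|,|v|\le1,\quad|f|\le C,
\end{equation}
and, in case (i), that $v=u+\chi$ with $\chi\in\ell\sign u$ and $\ell\le1$.

\medskip\noindent\textbf{Chain rule.} Let $\phi=\beta^{-1}$, let $g$ be Lipschitz, and let $G'=g\circ\phi$. Then
\begin{equation}\label{chain}
\iint\big(G(v)\partial_t\eta+fg(u)\eta\big)\,dx\,dt=\int\E(u,g(u)\eta)\,dt.
\end{equation}
This is standard (cf.\ \cite{AL}). For $g$ nondecreasing and $\eta\ge0$, one tests with the forward and backward time averages of $g(u)\eta$, and the convexity of $G$ gives the two inequalities. The general case follows by linearity. By approximation, $\eta$ may be the product of a test function in $t$ and a bounded, compactly supported $H^{\al/2}$ function of $x$.

If $\Phi'=g$ and $\Delta(b,a)=\Phi(b)-\Phi(a)-g(a)(b-a)$, then pointwise algebra gives
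\begin{equation}\label{breg}
\E(u,g(u)\eta)=\E(\Phi(u),\eta)+\iint\eta(x)\Delta(u(y),u(x))K\,dx\,dy.
\end{equation}
In case (i), take $g(s)=\min\{s^+/\ep,1\}$, let $\ep\to0$ and use Fatou's lemma. Do the same for $-u$. With $J^\pm(x,t)=\int u^\pm(y,t)K(x,y,t)\,dy$ we obtain
\begin{equation}\label{kato}
\partial_tu^\pm-Lu^\pm\le(\pm f-J^\mp)\one_{\{u^\pm>0\}}-J^\pm\one_{\{u^\pm=0\}}.
\end{equation}

Next, let $V$ and $F$ be bounded, with $\partial_tV-LV\le F$ in $B\times I$. Suppose that $F\le0$ on $\{V>0\}$ and that $V\le0$ for $x$ outside a compact subset of $B$. Mollifying in time and using \eqref{breg} with $\Phi(s)=(s^+)^2$, we find that $w=V^+$ satisfies
\begin{equation}\label{square}
\partial_tw^2-Lw^2\le-\Gamma(w)\qquad\text{in }\R^n\times I.
\end{equation}
In particular $\int w^2dx$ is nonincreasing, which is the comparison principle.

\medskip\noindent\textbf{Linear theory.} We quote two facts for kernels as in \eqref{norm}. The first is the H\"older estimate \cite{CCV,FK}: there is a universal $\gamma_0>0$ such that
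\begin{equation}\label{linear}
|W|\le1\ \text{ everywhere},\quad|\partial_tW-LW|\le Ch^{-\al}\ \text{ in }Q_h\qquad\Longrightarrow\qquad\osc_{Q_r}W\le C(r/h)^{\gamma_0}.
\end{equation}
(The right-hand side of the equation is removed by Duhamel's formula in $Q_{\sqrt{rh}}$.)

The second concerns the solution $\mathcal P_{t_1,t}g$ of the Cauchy problem with datum $g\ge0$ at time $t_1$. It is given by a kernel of integral one in each variable, and
\begin{equation}\label{heat}
\mathcal P_{t_1,t}g(x)\asymp\int\frac{s\,g(y)}{(s^{1/\al}+|x-y|)^{n+\al}}\,dy,\qquad s=t-t_1.
\end{equation}
The upper bound is in \cite{KW} and the representation formula in \cite[Appendix]{LW}. For the lower bound, \cite[Theorem 1.2]{LW} states that a nonnegative global solution $\psi$ starting at $t_1$ satisfies $\psi(x,t)\ge c\int s\,\psi(y,t)(s^{1/\al}+|x-y|)^{-n-\al}dy$. By linearity we may take $g$ supported in a ball of radius $s^{1/\al}$. The upper bound then keeps half of the mass in a fixed multiple of that ball, and the lower bound follows. The same holds for the backward equation.

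By \eqref{heat}, if $C_0$ is a large universal constant, the solution $\Psi=C_0(1-\mathcal P_{t_1,t}\one_{B_\varrho(x_0)})$ satisfies, for $t>t_1$,
\begin{equation}\label{barrier}
\Psi\ge0,\qquad\Psi\ge1\ \text{ outside }B_\varrho(x_0),\qquad\Psi\le C(t-t_1)\varrho^{-\al}\ \text{ in }B_{\varrho/2}(x_0).
\end{equation}
We call it the barrier of $B_\varrho(x_0)$ starting at $t_1$.

\section{Principal estimate}\label{princ}

The quantity $\Theta(\rho)$ below measures how far a subsolution is from a positive constant at scale $\rho$. It is essential that the bound on it is logarithmic in $\de$.

\begin{lemma}\label{principal}
There is a universal $N_0$ with the following property. Let $0\le W\le1$ and $\partial_tW-LW\le C$ in $Q_1(z_0)$. Suppose that $\sup_{Q_r(z_0)}W>\de$ and $\kappa r<\de^{N_0}$. Then
\begin{equation}\label{mass}
\int\frac{W(y,t_0-\rho^\al)}{(\rho+|y-x_0|)^{n+\al}}\,dy\ge c\de^2\rho^{-\al}\qquad\text{for a.e. }\rho\in(\kappa r,\de^{N_0}).
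\end{equation}
Moreover, there is a function $w$ with $0\le w\le W$ such that
\begin{equation}\label{wiener}
\int_{\kappa r}^{\de^{N_0}}\Theta(\rho)\frac{d\rho}\rho\le C\log\frac1\de.
\end{equation}
Here
\[
m(\rho)=\fint_{B_\rho(x_0)}w(\cdot,t_0-\rho^\al),\qquad E(\rho)=\rho^{\al-n}[w(\cdot,t_0-\rho^\al)]^2_{B_\rho(x_0)},
\]
and $\Theta=\min\{1,E/m^2\}$ if $m\ge\de/4$, while $\Theta=1$ otherwise.
\end{lemma}

\begin{proof}
Let $z_0=0$ and $t_1=-\de^{\al N_0}$. Let $\Psi$ be the barrier of $B_{1/2}$ starting at $t_1$, and put
\[
w=(W-\Psi-C(t-t_1))^+.
\]
Then \eqref{square} holds, and $w\ge W-\de/2$ in $Q_r$ if $N_0$ is large. Choose a Lebesgue point $t'\in(-r^\al,r^\al)$ of $t\mapsto w(\cdot,t)\in L^2$ such that $A=\{x\in B_r:w(x,t')>\de/2\}$ has positive measure. Let $\psi$ solve $\partial_t\psi+L\psi=0$ for $t<t'$, with $\psi(\cdot,t')=\one_A/|A|$. Testing \eqref{square} with $\psi$, we see that $I(t)=\int w^2\psi\,dx$ satisfies
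\[
I'\le-\int\Gamma(w)\psi\,dx,\qquad\de^2/4\le I\le1\qquad\text{in }(t_1,t').
\]
At $t=-\rho^\al$ with $\rho>\kappa r$, \eqref{heat} gives $\psi(y,t)\asymp\rho^\al(\rho+|y|)^{-n-\al}$. Since $w^2\le W$, this proves \eqref{mass}.

At the same time $t$, let $\mathcal D=\rho^\al\int\Gamma(w)\psi\,dx$. Since $\psi\ge c\rho^{-n}$ in $B_\rho$, we have $\mathcal D\ge cE$. By Jensen's inequality we also have
\[
\mathcal D\ge c\fint_{B_\rho}\int\frac{\rho^\al(w(x)-w(y))^2}{(\rho+|y|)^{n+\al}}\,dy\,dx\ge c\int(w-m)^2\psi\,dy.
\]
Hence $I\le2m^2+C\mathcal D$. So either $\mathcal D\ge cI$, or $m^2\ge I/4\ge\de^2/16$. In both cases $\Theta\le C\mathcal D/I$. The integral in \eqref{wiener} is therefore at most $C$ times the total decrease of $\log I$, and that decrease is at most $\log(4/\de^2)$.
\end{proof}

We shall often use the elementary inequality $\fint_{B_\rho(x_0)}(w-m)^2\le CE$. It shows, for instance, that
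\begin{equation}\label{zero}
\Theta(\rho)\ge c\,\frac{|\{W(\cdot,t_0-\rho^\al)=0\}\cap B_\rho(x_0)|}{|B_\rho|}.
\end{equation}

\section{Separation of the phases}\label{sep}

In this section $u$ is a normalized solution in case (i), and $z_0\in Q_1$. By \eqref{kato}, Lemma \ref{principal} applies to both $u^+$ and $u^-$.

\begin{lemma}\label{minlemma}
There is a universal $\sigma\in(0,\al/2]$ such that, for $0<r\le1$,
\[
\min\Big\{\sup_{Q_r(z_0)}u^+,\ \sup_{Q_r(z_0)}u^-\Big\}\le2r^\sigma.
\]
\end{lemma}

\begin{proof}
Let $2\de>0$ be the minimum. At each time, one of $u^\pm$ vanishes on half of $B_\rho(x_0)$. If $\kappa r<\de^{N_0}$, we add the two inequalities \eqref{wiener} and use \eqref{zero} to get $\log(\de^{N_0}/(\kappa r))\le C\log(1/\de)$. In either case $r\ge\de^N$.
\end{proof}

According to \eqref{kato}, the positive phase acts on the negative one as an absorption. The next lemma says that an absorption removes a small phase completely. Its proof is in the Appendix.

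\begin{lemma}\label{dead}
There is a universal $\ep_1>0$ such that the following holds. If $W$ is bounded,
\[
0\le W\le\ep_1(1+|x|)^{\al/2}\ \text{ in }\R^n\times(-1,1),\qquad\partial_tW-LW\le-\one_{\{W>0\}}\ \text{ in }Q_1,
\]
then $W=0$ a.e.\ in $B_{1/2}\times(-\frac12,\frac12)$.
\end{lemma}

\begin{prop}\label{onephase}
There is a universal $N_1\ge N_0$ such that, if $R=\de^{N_1}$ and $\sup_{Q_R(z_0)}u>\de$, then
\begin{equation}\label{melt}
u\ge0\qquad\text{and}\qquad\partial_t\chi\ge\tfrac12J^+\one_{\{u=0\}}\qquad\text{in }Q_R(z_0).
\end{equation}
\end{prop}

\begin{proof}
Translate $z_0$ to the origin. We choose, in this order, a small $\ep_0$, a large $N'\ge N_0$, and a larger $N_1$.

\emph{Step 1: a good scale.} Apply Lemma \ref{principal} to $u^+$ with $r=R$. If $N_1$ is large, \eqref{wiener} shows that $\Theta(\rho)\le\ep_0$ on a subset of $(\kappa R,\de^{N'})$ of positive measure. Fix such a $\rho$ for which $t_1=-\rho^\al$ is a Lebesgue point of $t\mapsto v(\cdot,t)\in L^1(B_1)$. Then $m\ge\de/4$ and $E\le\ep_0m^2$. Take a cutoff $\one_{B_{\rho/2}}\le\zeta\le\one_{B_{3\rho/4}}$ with $|\nabla\zeta|\le C/\rho$, and put
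\[
\varphi=\zeta\min\{(2w(\cdot,t_1)/m-1)^+,1\}.
\]
If $\ep_0$ is small, then $w(\cdot,t_1)\ge3m/4$ on half of $B_{\rho/2}$. Therefore
\begin{equation}\label{phi}
\int\varphi^2\ge c\rho^n,\qquad\E(\varphi,\varphi)\le C\rho^{n-\al}\ \text{ at all times},\qquad u(\cdot,t_1)\ge\de/8\ \text{ on }\{\varphi>0\}.
\end{equation}

For $R\le\varrho\le1$ we have $\sup_{Q_\varrho}u^-\le2\varrho^\sigma/\de$. This follows from Lemma \ref{minlemma} if $2\varrho^\sigma\le\de$, and from $|u|\le1$ otherwise. So, with $\ep=2(2\rho)^\sigma/\de$,
\begin{equation}\label{neg}
u^-(y,t)\le\ep\max\{1,|y|/(2\rho)\}^\sigma\quad(y\in\R^n,\ |t|<\rho^\al),\qquad|f|\le C\ep\rho^{-\al}.
\end{equation}
By the choice of $N'$ we can make $\ep/\de$ as small as we wish.

\emph{Step 2: the positive phase persists.} We use \eqref{chain} with the weight $\varphi^2$ and with $g(s)=1/\max\{s+2\ep,\ep\}$. In $B_{2\rho}\times(-\rho^\al,\rho^\al)$ we have $u\ge-\ep$. There $g(u)=1/(u+2\ep)$ and, up to a constant,
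\[
G(v)=\log(u+2\ep)+\chi/(2\ep).
\]
For $x,y\in B_{2\rho}$ we apply the inequality $(A-B)(a^2/A-b^2/B)\le(a-b)^2$, valid for $A,B>0$. For $x\in B_\rho$ and $y\notin B_{2\rho}$ we use $(u(x)-u(y))g(u(x))\le1+u^-(y)/\ep$. Together with \eqref{phi} and \eqref{neg}, these give
\[
\frac d{dt}\int\varphi^2G(v)\ge-\E(\varphi,\varphi)-\frac1\ep\int\varphi^2\Big(|f|+\int_{|y|>2\rho}u^-(y)K\,dy\Big)dx\ge-C\rho^{n-\al}.
\]
On $\{\varphi>0\}$ we have $\chi(\cdot,t)\le\ell=\chi(\cdot,t_1)$, so the latent heat has a favorable sign. Hence
\[
\int\varphi^2\log(u(\cdot,t)+2\ep)\ge(\log\de-C)\int\varphi^2\qquad\text{for a.e. }|t|<\rho^\al.
\]
By Jensen's inequality and the smallness of $\ep/\de$, we get $\fint_{B_\rho}u^+(\cdot,t)\ge c\de$. Thus, with a universal $c_3$ independent of $N'$,
\begin{equation}\label{Jlow}
J^+\ge2c_3\de\rho^{-\al}\qquad\text{in }Q_\rho.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{kato}, \eqref{neg} and \eqref{Jlow}, Lemma \ref{dead} applies to $u^-(\rho x,\rho^\al t)/(c_3\de)$. So $u\ge0$ in $B_{\rho/2}\times(-\rho^\al/2,\rho^\al/2)$. Since $\kappa R<\rho$, in $Q_R$ we have $Lu=Lu^+-J^-$ and
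\[
J^-+|f|\le C\ep\rho^{-\al}\le J^+/2.
\]
Finally, \eqref{kato} gives
\[
\partial_t\chi=(Lu^+-\partial_tu^+)-J^-+f\ge(J^+-J^-+f)\one_{\{u=0\}}\qquad\text{in }Q_R.\qedhere
\]
\end{proof}

\section{Oscillation decay}\label{decay}

For $0<r\le1$ we estimate the size of the open set
\[
S(r,\de)=\Big\{z\in Q_1:\osc_{Q_r(z)}u>\de\Big\}.
\]
Let $h$ be the power of $2$ in $[r\de^{-N_2},2r\de^{-N_2})$. The universal exponent $N_2$ is so large that $h>\kappa r$ and $C(2r/h)^{\gamma_0}\le\de$, with the constants of \eqref{linear}.

We begin with case (i). Let $S^+$ be the set of $z\in S(r,\de)$ with $\sup_{Q_r(z)}u>\de$. Then $S(r,2\de)$ is covered by $S^+$ and the corresponding set for $-u$. Let $R=\de^{N_1}$, and let $H$ be the largest power of $2$ with $(4\sqrt nH)^\al\le R^\al/4$. In the next three lemmas we assume $h\le H$, and we write
\[
\mathcal J(x,t)=\int\frac{u^+(y,t)}{(h+|y-x|)^{n+\al}}\,dy.
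\]

\begin{lemma}\label{budget}
If $z_0\in S^+$, then
\begin{equation}\label{bud}
\int_{t_0-R^\al}^{t_0-h^\al}\mathcal J(x_0,t)\,dt\le C,\qquad\mathcal J(x_0,t_0-s)\ge\frac{c\de^2}s\quad\text{for a.e. }s\in(h^\al,R^\al).
\end{equation}
In particular, $\log(R/h)\le C\de^{-2}$ whenever $S^+\ne\emptyset$.
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{mass}. For the first, note that \eqref{melt} holds in $Q_R(z_0)$. If $\chi=\ell$ a.e.\ in $Q_h(z_0)$, then $u$ solves the linear equation there, and \eqref{linear} contradicts $z_0\in S(r,\de)$.

By Fubini's theorem we can therefore pick $x^*\in B_h(x_0)$ with two properties: \eqref{melt} holds along $x=x^*$ as an inequality in $t$, and $\chi(x^*,t)<\ell$ on a subset of $(t_0-h^\al,t_0+h^\al)$ of positive measure. As $\chi(x^*,\cdot)$ is nondecreasing, we have $\chi(x^*,t)<\ell$, and so $u(x^*,t)=0$, for a.e.\ $t\in(t_0-R^\al,t_0-h^\al)$. Integrating \eqref{melt} over this interval gives $\int J^+(x^*,t)\,dt\le4$. It remains to observe that $\mathcal J(x_0,t)\le CJ^+(x^*,t)$.
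\end{proof}

\begin{lemma}\label{times}
For every $x_0$, the set $\{t:(x_0,t)\in S^+\}$ has measure at most $\de^{-N}r^\al$.
\end{lemma}

\begin{proof}
Let $t_1<\dots<t_k$ be $h^\al$-separated points of this set that lie in an interval of length $R^\al/2$. The intervals $(t_i-2h^\al,t_i-h^\al)$ are disjoint and contained in $(t_k-R^\al,t_k-h^\al)$. By \eqref{bud}, each contributes at least $c\de^2$ to an integral bounded by $C$. So $k\le C\de^{-2}$, and the measure in question is at most $C\de^{-2}(h/R)^\al$.
\end{proof}

The spatial count is more delicate, because large oscillations at different places may occur at different times. We order them in time and show that each one lowers the capacity of the remaining ice by a definite amount.

\begin{lemma}\label{columns}
The projection of $S^+$ on $\R^n$ has measure at most $\de^{-N}r^\al$.
\end{lemma}

\begin{proof}
Fix a dyadic cube $P_0$ of side $H$ and a time interval $I$ of length $R^\al/2$. We consider the dyadic cubes $P\subset P_0$ of side $r_P\ge h$, and call those of side $h$ leaves. Let $P_1,\dots,P_k$ be the leaves for which there is a point $z_i=(x_i,t_i)\in S^+\cap(P_i\times I)$, numbered so that $t_1\ge\dots\ge t_k$. Since $Q_1$ is covered by $\de^{-N}$ sets $P_0\times I$, and $H\asymp\de^{N_1}$, it suffices to prove
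\begin{equation}\label{kbound}
k\le\de^{-N}(H/h)^{n-\al}.
\end{equation}
By \eqref{bud} at $z_j$ and the ordering,
\begin{equation}\label{leaf}
\int_{t_i-R^\al/2}^{t_i-h^\al}\fint_{P_j}u^+\,dx\,dt\le Ch^\al\qquad\text{for }1\le j\le i.
\end{equation}

\emph{Step 1: a discrete capacity.} For $0\le i\le k$, set $\Cp_i=\de^4$ on the leaves $P_1,\dots,P_i$ and $\Cp_i=0$ on the other leaves. On larger cubes define
\begin{equation}\label{rec}
\Cp_i(P)=2^{\al-n}\sum_{P'\text{ child of }P}\frac{\Cp_i(P')}{1+\Cp_i(P')}.
\end{equation}
These numbers are nondecreasing in $i$ and at most $2^\al$. Let $\widehat{P'}$ denote the parent of $P'$. Since $\min_b\{(a-b)^2+\lambda b^2\}=\frac\lambda{1+\lambda}a^2$, induction from the leaves gives, for any function $g$,
\begin{equation}\label{tree}
\Cp_i(P)\,r_P^{n-\al}g_P^2\le\sum_{P'\subsetneq P}r_{P'}^{n-\al}(g_{P'}-g_{\widehat{P'}})^2+\de^4h^{n-\al}\sum_{1\le j\le i,\ P_j\subset P}g_{P_j}^2.
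\end{equation}
By Jensen's inequality, the first sum is at most
\[
C\iint_{P\times P}(g(x)-g(y))^2\sum_{P'\ni x,y}r_{P'}^{-n-\al}\,dx\,dy\le C[g]_P^2.
\]

\emph{Step 2: a Wiener sum.} We claim that, for $1\le i\le k$,
\begin{equation}\label{sum}
\sum_{P\supset P_i}\Cp_i(P)\le C\log\frac1\de.
\end{equation}
Apply Lemma \ref{principal} to $u^+$ at $z_i$. Let $P\supset P_i$ and $2\sqrt n\,r_P<\rho<4\sqrt n\,r_P$, so that $P\subset B_\rho(x_i)$. We use \eqref{tree} with $g=w(\cdot,t_i-\rho^\al)$, noting that $m^2\le2g_P^2+CE$ and $g_{P_j}^2\le\fint_{P_j}u^+$. If $\Theta(\rho)<1$, then $m\ge\de/4$, and division by $r_P^{n-\al}m^2$ gives
\[
\Cp_i(P)\le C\Theta(\rho)+C\de^2\Big(\frac h{r_P}\Big)^{n-\al}\sum_{1\le j\le i,\ P_j\subset P}\fint_{P_j}u^+(\cdot,t_i-\rho^\al).
\]
If $\Theta(\rho)=1$ this is trivially true.

Integrate with respect to $d\rho/\rho$ over the stated range. There are at most $(r_P/h)^n$ terms in the sum, and by \eqref{leaf} each has integral at most $C(h/r_P)^\al$. Hence
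\[
\Cp_i(P)\le C\int_{2\sqrt n\,r_P}^{4\sqrt n\,r_P}\Theta(\rho)\frac{d\rho}\rho+C\de^2.
\]
By Lemma \ref{budget} there are at most $C\de^{-2}$ cubes $P\supset P_i$. So \eqref{sum} follows from \eqref{wiener}.

\emph{Step 3: telescoping.} The increment $\Delta_i=\Cp_i-\Cp_{i-1}$ vanishes except on the cubes containing $P_i$. For such a cube $P\ne P_0$, \eqref{rec} gives
\[
\Delta_i(\widehat P)=\frac{2^{\al-n}\Delta_i(P)}{(1+\Cp_i(P))(1+\Cp_{i-1}(P))}\ge2^{\al-n}e^{-2\Cp_i(P)}\Delta_i(P).
\]
Starting from $\Delta_i(P_i)=\de^4$ and using \eqref{sum}, we obtain $\Delta_i(P_0)\ge\de^N(h/H)^{n-\al}$. Since $\sum_i\Delta_i(P_0)=\Cp_k(P_0)\le2^\al$, this proves \eqref{kbound}.
\end{proof}

\begin{prop}\label{count}
In case (i), $S(r,\de)$ is empty if $\log(1/r)>C\de^{-2}$. For all $0<r\le1$, its projection on $\R^n$ and each of its sections $\{t:(x,t)\in S(r,\de)\}$ have measure at most $\de^{-N}r^\al$. Consequently, after enlarging $N$,
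\begin{equation}\label{size}
|S(r,\de)|\le\de^{-N}r^{2\al}.
\end{equation}
\end{prop}

\begin{proof}
Apply the three lemmas to $u$ and $-u$, with $\de/2$ in place of $\de$. In the excluded case $h>H$, the radius $r$ is at least a universal power of $\de$, and all the assertions are trivial.
\end{proof}

In case (ii) we use an $L^2$ bound for $\partial_tu$ instead, together with the following quantitative form of \cite[Lemma 4.1]{ACM}. It is proved in the Appendix.

\begin{lemma}\label{DG}
Let $z_0\in Q_1$, $2r\le1$ and $k\in\R$. If $|\{u>k\}\cap Q_{2r}(z_0)|\le\de^N|Q_{2r}|$, with $N$ large and universal, then $u\le k+\de$ in $Q_r(z_0)$.
\end{lemma}

\begin{prop}\label{general}
Estimate \eqref{size} holds in case (ii).
\end{prop}

\begin{proof}
Taking $g(s)=s$ in \eqref{chain} gives the Caccioppoli estimate $\int_{-3}^3\int_{B_3}\Gamma(u)\le C$. Let $U(t)=\frac1\tau\int_t^{t+\tau}u$ and $p=\partial_tU$. Let $\zeta$ be a cutoff compactly supported in $B_3\times(-3,3)$ and equal to one on $B_2\times(-2,2)$. Since $K$ does not depend on $t$, the function $(v(t+\tau)-v(t))/\tau$ differs from $LU$ by at most $C$. Testing with $\zeta^2p$ gives
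\[
c_1\|\zeta p\|_2^2\le-\int\E(U,\zeta^2p)\,dt+C\|\zeta p\|_2.
\]
With subscripts denoting evaluation, write
\[
\zeta_x^2p_x-\zeta_y^2p_y=\zeta_x\zeta_y(p_x-p_y)+(\zeta_x-\zeta_y)(\zeta_xp_x+\zeta_yp_y).
\]
The first term produces $\frac12\zeta_x\zeta_y\partial_t(U_x-U_y)^2K$, whose integral is bounded by $C$ after an integration by parts in $t$. The second contributes at most $C\|\zeta p\|_2$ by the Cauchy--Schwarz inequality. Letting $\tau\to0$, we get $\int_{-2}^2\int_{B_2}|\partial_tu|^2\le C$.

We may assume $h\le1$, since otherwise \eqref{size} is trivial. Let $z_0\in S(r,5\de)$, and let $\bar u(x)$ be the average of $u(x,\cdot)$ over $|t-t_0|<h^\al$. Then $|L\bar u|\le Ch^{-\al}$ in $B_h(x_0)$, so $\osc_{B_{2r}(x_0)}\bar u\le\de$ by \eqref{linear}. By Lemma \ref{DG}, applied to $u$ and $-u$, the set $\{|u-\bar u|>\de\}$ must fill a fraction at least $\de^N$ of $Q_{2r}(z_0)$. Hence
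\[
\de^{N+2}|Q_{2r}|\le\iint_{Q_{2r}(z_0)}(u-\bar u)^2\le Cr^\al h^\al\iint_{Q_h(z_0)}|\partial_tu|^2.
\]
Integration in $z_0$ gives $|S(r,5\de)|\le C\de^{-N-2}r^{-n}h^{n+2\al}$, which implies \eqref{size}.
\end{proof}

\section{H\"older continuity}\label{hold}

We return to the original variables and write $\omega_r(z)=\osc_{Q_r(z)}u$. We identify $u$ with its precise representative, and define
\begin{align*}
\Sigma&=\{z\in Q:\ \text{there is no }\gamma>0\text{ with }\omega_r(z)=O(r^\gamma)\text{ as }r\to0\},\\
\mathcal T&=\{t\in(0,T):\ \text{there is no }\gamma>0\text{ with }u(\cdot,t)\in C^{0,\gamma}_{loc}(\Omega)\}.
\end{align*}

\begin{thm}\label{main}
There is a universal $q<\infty$ with the following property. Let $u$ be a bounded weak solution of \eqref{eq} in case (i), and let $B\times I\Subset Q$ be a cylinder. Then $u$ is continuous in $Q$. Moreover, with $C$ depending also on $B\times I$, $Q$, $\ell$ and $\|u\|_\infty$:
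\begin{itemize}
\item[(a)] If $z,z'\in B\times I$ and $u(z)u(z')<0$, then $|u(z)-u(z')|\le C\,d(z,z')^{1/q}$. In particular, $u$ is H\"older continuous at every point of $Q\cap\overline{\{u>0\}}\cap\overline{\{u<0\}}$.
\item[(b)] For every $x\in B$ and all $t_0<\dots<t_k$ in $I$, we have $\sum_j|u(x,t_j)-u(x,t_{j-1})|^q\le C$.
\item[(c)] For small $r$,
\[
\sup_{x\in B}\int_I\omega_r(x,t)^q\,dt+\int_B\sup_{t\in I}\omega_r(x,t)^q\,dx\le Cr^\al.
\]
\item[(d)] For small $r$, we have $\iint_{B\times I}\omega_r^q\,dx\,dt\le Cr^{2\al}$.
\item[(e)] If $n<\al$, then $u$ is locally H\"older continuous in $Q$. If $n\ge\al$, then $\Sigma$ has parabolic dimension at most $n-\al$, and $\mathcal T$ has Hausdorff dimension at most $\min\{1,n/\al-1\}$. In particular, $|\mathcal T|=0$ if $n<2\al$.
\end{itemize}
Statements (d) and (e) also hold in case (ii), with $C$ depending on $\|v\|_\infty$ in place of $\ell$.
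\end{thm}

\begin{proof}
By covering, it is enough to consider a normalized solution in $Q_{1/2}$. The normalization affects the constants but not the exponents. The first assertion of Proposition \ref{count} gives $\omega_r\le C|\log r|^{-1/2}$, so $u$ is continuous in case (i).

(a) By symmetry, assume $u(z)\ge-u(z')>0$, and let $\de=u(z)/2$. Proposition \ref{onephase} shows that $d(z,z')\ge\de^{N_1}$. On the other hand, $|u(z)-u(z')|\le4\de$. For the second assertion, let $z'$ tend to the given point through the phase opposite to that of $z$.

(b) Suppose that the increment of $u(x,\cdot)$ over $[t_{j-1},t_j]$ exceeds $\de$ in absolute value. Choose $r$ such that $r^\al$ is a power of $2$ and $r^\al/2\le t_j-t_{j-1}<r^\al$. At most one such interval has $r>1$. Each of the others lies in the section of $S(r,\de)$ above $x$. By Proposition \ref{count}, each value of $r$ occurs at most $2\de^{-N}$ times, and at most $C\de^{-2}$ values occur. So at most $C\de^{-N-2}$ increments exceed $\de$, and any $q>N+2$ will do.

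(c) and (d) follow by multiplying the bounds of Propositions \ref{count} and \ref{general} by $\de^{q-1}$ and integrating in $\de$.

(e) If $r$ is small and $z\in S(r,\de)\cap Q_{1/2}$, then $Q_r(z)\subset S(\kappa r,\de)$. Take a maximal disjoint family of such cylinders. By \eqref{size}, it follows that $S(r,r^\gamma)\cap Q_{1/2}$ is covered by at most
\[
Cr^{-(n-\al)-N\gamma}
\]
cylinders of radius $\kappa r$. If $n<\al$ and $N\gamma<\al-n$, this number is less than one for small $r$, so $u$ is H\"older continuous.

Now let $n\ge\al$. The points of $Q_{1/2}$ that lie in $S(2^{-j},2^{-j\gamma})$ for infinitely many $j$ form a set of parabolic dimension at most $n-\al+N\gamma$. At all other points $\omega_r=O(r^\gamma)$. Likewise, the times that lie in infinitely many of the projections of the sets $S(2^{-j},2^{-j\gamma})\cap Q_{1/2}$ form a set of dimension at most $(n-\al+N\gamma)/\al$. At all other times of $Q_{1/2}$ we have $u(\cdot,t)\in C^{0,\gamma}(B_{1/2})$. We cover $Q$ by countably many cylinders, with the same $\gamma$ in each, and then let $\gamma\to0$.
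\end{proof}

\section{Optimality}\label{opt}

In this section $n>\al$, $K=|x-y|^{-n-\al}$, $\beta(s)=s+\sign s$, $T=1$, and $\Omega$ is a ball. We prescribe the ice, solve the linear problem outside it, and check that the heat absorbed at each point is bounded. The latent heat is then read off from the solution. Constants may now depend on the data of the construction.

\begin{prop}\label{example}
Let $Z\subset\Omega$ be a compact set carrying a measure $\nu$ with $\nu(B_r(a))\asymp r^{n-\al}$ for $a\in Z$ and $r\le1$. Let $\tau:Z\to(0,1)$ satisfy $|\tau(a)-\tau(a')|\le C|a-a'|^\al$. Then there is a bounded weak solution $u\ge0$ of \eqref{eq}, vanishing outside $\Omega$, such that for every $a\in Z$ the function $u(\cdot,\tau(a))$ satisfies no H\"older condition at $a$.
\end{prop}

\begin{proof}
For $0<s\le2$, put $\lambda(s)=\log(6/s)$ and $\varrho(s)=\theta s^{1/\al}\lambda(s)^{-1/(2n)}$, and let $\varrho(0)=0$. The constant $\theta>0$ is small; in particular $B_{2\varrho(2)}(a)\Subset\Omega$ for all $a\in Z$. The ice will be the compact set
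\[
\mathcal F=\{(x,t):\ -1\le t\le\tau(a)\ \text{ and }\ |x-a|\le\varrho(\tau(a)-t)\ \text{ for some }a\in Z\},
\]
whose sections decrease in time.

Let $u_j$ solve $\partial_tu_j-Lu_j=-j\one_{\mathcal F}u_j$ in $\Omega\times(-1,1)$, with $u_j=0$ outside $\Omega$ and $u_j(\cdot,-1)=\one_\Omega$. The $u_j$ decrease to a function $u$ with $0\le u\le1$. By the energy inequality, $u\in L^2(-1,1;H^{\al/2}(\R^n))$ and $u=0$ on $\mathcal F$. In $\Omega\times(-1,1)$, the distribution $\mu=Lu-\partial_tu$ is a nonnegative measure supported in $\mathcal F$. Off $\mathcal F$, the function $u$ is continuous. It is also positive there, by comparison with the Dirichlet heat flow in the increasing open sets $\{x\in\Omega:(x,t)\notin\mathcal F\}$.

\emph{Step 1: upper bounds.} Apply Lemma \ref{principal} at $(a,\tau(a))$, after a fixed dilation. By \eqref{zero}, $\Theta(\rho)\ge c|\log\rho|^{-1/2}$. So \eqref{wiener} gives
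\begin{equation}\label{tip}
\sup_{Q_r(a,\tau(a))}u\le C\exp(-c|\log r|^{1/2})\le C|\log r|^{-4}\qquad\text{for small }r.
\end{equation}
Fix $t\in[0,\tau(a))$, and let $s=\tau(a)-t$ and $\varrho=\varrho(s)$. Using \eqref{tip} for $|y-a|\le s^{1/(2\al)}$, and $u\le1$ elsewhere, we get
\[
u(y,t')\le C\lambda(s)^{-4}(1+|y-a|/\varrho)^{\al/4}\qquad\text{for }y\in\R^n,\ t-\varrho^\al\le t'\le t.
\]
Divide by $C\lambda(s)^{-4}$ and rescale $B_\varrho(a)\times(t-\varrho^\al,t)$ to $B_1\times(0,1)$. This produces a subsolution $\tilde u\le(1+|y|)^{\al/4}$ in $A\times(0,1)$, where $A=B_2\setminus\overline B_1$, and $\tilde u$ vanishes on $B_1$.

Let $g\ge0$ be smooth, zero on $B_{3/2}$, and equal to $(1+|y|)^{\al/4}$ outside $B_2$. Let $Y(\cdot,t')$ be the Dirichlet heat flow of $\one_A$ in $A$, and let $X=\int_0^\infty Y\,dt'$. Then $-LX=1$ in $A$ and $X=0$ outside $A$, so $X\le C\operatorname{dist}(\cdot,A^c)^{\al/2}$ by \cite{RS}. Since $Lg$ is bounded in $A$, comparison gives $\tilde u\le g+C(X+Y)$. Also $Y(\cdot,1)\le X$, because $Y$ decreases in time. Scaling back,
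\begin{equation}\label{edge}
u(y,t)\le C\lambda(s)^{-4}\Big(\frac{(|y-a|-\varrho(s))^+}{\varrho(s)}\Big)^{\al/2}\qquad\text{for all }y\in\R^n.
\end{equation}

\emph{Step 2: the latent heat.} Let $(x^*,t^*)\in\mathcal F$ with $t^*\ge0$. Thus $|x^*-a|\le\varrho(s^*)$ for some $a\in Z$, where $s^*=\tau(a)-t^*$. Let $0<t<t^*$ and $s=\tau(a)-t$. The numerator in \eqref{edge} is at most $|y-x^*|$. It vanishes unless $|y-x^*|\ge\varrho(s)-\varrho(s^*)\ge c\varrho(s)(1-s^*/s)$. Since $\varrho(s)^{-\al}\le C\lambda(s)/s$ and $\al<2$, we find
\begin{equation}\label{absorbed}
\int_0^{t^*}\!\!\int\frac{u(y,t)}{|y-x^*|^{n+\al}}\,dy\,dt\le C\int_{s^*}^1\Big(1-\frac{s^*}s\Big)^{-\al/2}\frac{ds}{s\lambda(s)^3}\le C.
\end{equation}

Given $B_{2\ep}(x)\Subset\Omega$, let $(x^*,t^*)$ be a latest point of $\mathcal F$ in $\overline B_{2\ep}(x)\times[0,1)$. (If there is none, $\mu$ vanishes there.) A standard cutoff $\one_{B_\ep(x)}\le\zeta\le\one_{B_{2\ep}(x)}$ satisfies $|L\zeta(y)|\le C\ep^n|y-x^*|^{-n-\al}$. Hence, by \eqref{absorbed},
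\[
\mu(B_\ep(x)\times(0,1))\le\int\zeta\,dy+\int_0^{t^*}\!\!\int u|L\zeta|\,dy\,dt\le C\ep^n.
\]
So the measure $\mu(\,\cdot\times(t,1))$ has a density $D(\cdot,t)$, with $0\le D\le C_1$ for $0<t<1$. We have $\partial_tD=-\mu$, and $D=0$ off $\mathcal F$. Therefore $u/C_1$ solves \eqref{eq}, with $v=1+(u-D)/C_1\in\beta(u/C_1)$. In particular, $u$ is continuous in $Q$.

\emph{Step 3: lower bounds.} Fix $a\in Z$ and let $t_a=\tau(a)$. Suppose that $r$ is small and that
\begin{equation}\label{ind}
u(\cdot,t_a-r^\al)\ge m>0\quad\text{on a set }A_r\subset B_r(a)\text{ with }|A_r|\ge|B_r|/2.
\end{equation}
Let $V=\mathcal P_{t_a-r^\al,t}\one_{A_r}$ for $t\le t_a$. By \eqref{heat}, there are $c_0$ and $M$, depending only on $n$ and $\al$, such that $V\ge4c_0$ in $B_r(a)\times[t_a-r^\al/2,t_a]$ and $V\le c_0$ outside $B_{Mr}(a)$.

Let $(x,t)\in\mathcal F$ with $t\ge t_a-r^\al$ and $|x-a|\le Mr$, and let $a'\in Z$ be a corresponding center. Since $\theta$ is small,
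\[
|x-a'|\le\theta(r^\al+C|a-a'|^\al)^{1/\al}\le(r+|a-a'|)/2.
\]
So $|a-a'|\le(2M+1)r$, and then $|x-a'|\le\varrho(Cr^\al)=:\eta_rr$, where $\eta_r\to0$ as $r\to0$. Let $U$ be the mollification, at scale $\eta_rr$, of
\[
\frac C{\log(1/\eta_r)}\int_{B_{(2M+2)r}(a)}|\cdot-\,y|^{\al-n}\,d\nu(y).
\]
Then $LU\le0$. The lower bound on $\nu$ gives $U(x)\ge1$ at all the points $x$ just considered, if $C$ is large. The upper bound on $\nu$ gives $\fint_{B_r(a)}U\le C/\log(1/\eta_r)\to0$.

The subsolution $m(V-c_0-U)$ is nonpositive on $\mathcal F$ and outside $B_{Mr}(a)$. By comparison, it lies below every $u_j$. Hence
\[
u\ge2c_0m\qquad\text{on }\big(B_r(a)\cap\{U<c_0\}\big)\times[t_a-r^\al/2,t_a].
\]
Fix any $\xi>0$ with $\xi^\al\le\frac12$. For all small $r$, the set $\{U<c_0\}$ covers half of $B_{\xi r}(a)$. Thus \eqref{ind} holds again, with $(\xi r,2c_0m)$ in place of $(r,m)$.

To start the iteration, note that \eqref{ind} holds with some $m$ at every small radius $r_0$. Indeed, $u>0$ off $\mathcal F$, and $\{U\ge1\}$ occupies a small fraction of the ball. We conclude that
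\[
\sup_{B_{\xi^kr_0}(a)}u(\cdot,t_a)\ge(2c_0)^km\qquad\text{for all }k\ge1.
\]
Since $u(a,t_a)=0$, a H\"older condition of exponent $\gamma$ at $a$ would force $2c_0\le\xi^\gamma$. This is false for small $\xi$.
\end{proof}

\begin{thm}\label{sharp}
For every $\al\in(0,2)$ and $n>\al$, there is a bounded weak solution of the Stefan problem for the fractional Laplacian in a ball, with zero exterior data, for which $\Sigma$ has parabolic dimension $n-\al$ and $\mathcal T$ has dimension $\min\{1,n/\al-1\}$. If $n\ge2\al$, then $\mathcal T\supset[\frac14,\frac34]$. In particular, for no $q$ can the power $2\al$ in Theorem \ref{main}(d) be increased.
\end{thm}

\begin{proof}
Let $Z$ be the Cantor set obtained from the unit cube by keeping, at each step, the $2^n$ corner cubes of ratio $b=2^{-n/(n-\al)}<\frac12$. Its natural measure satisfies the hypothesis of Proposition \ref{example}. Code $a\in Z$ by digits $i_k\in\{0,\dots,2^n-1\}$, and put
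\[
\tau(a)=\frac14+\frac12\sum_{k\ge1}i_k\xi^k,\qquad\xi=\min\{2^{-n},b^\al\}.
\]
If $a$ and $a'$ first differ at the $k$th digit, then $|a-a'|\asymp b^k$ and $|\tau(a)-\tau(a')|\le C\xi^k\le C|a-a'|^\al$. So Proposition \ref{example} applies, with $\Omega$ any ball containing $Z$.

The set $\Sigma$ contains the graph of $\tau$, which projects onto $Z$ and hence has dimension at least $n-\al$. The set $\mathcal T$ contains $\tau(Z)$. If $n\ge2\al$, then $\xi=2^{-n}$ and $\tau(Z)=[\frac14,\frac34]$. Otherwise $\tau(Z)$ is a Cantor set with $2^n$ pieces of ratio $b^\al$, and its dimension is $(n-\al)/\al$. The matching upper bounds are Theorem \ref{main}(e). Finally, a larger power in (d) would, by the proof of (e), make the dimension of $\Sigma$ less than $n-\al$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{dead}]
Fix $z'=(x',t')\in B_{1/2}\times(-\frac12,\frac12)$; all balls below are centered at $x'$. Let $\lambda=1/(2\kappa)$ and $\ep_2=2\ep_1\lambda^{-2}$. We claim that
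\[
\sup_{Q_{\lambda^k}(z')}W\le\ep_2\lambda^{2k}\qquad\text{for all }k\ge1.
\]
This proves the lemma, by Lebesgue's differentiation theorem. The case $k=1$ holds by hypothesis.

Assume the claim up to $k$, and put $\varrho=\lambda^k$ and $M=\ep_2\varrho^2$. For $x\in B_{\varrho/2}$ and $|t-t'|<\varrho^\al$,
\[
\int_{\R^n\setminus B_\varrho}W(y,t)K\,dy\le C\ep_2\sum_{j\ge0}\lambda^{(2-\al)j}\le\frac12
\]
if $\ep_1$ is small. Let $t_1>t'-\varrho^\al$, let $\Psi$ be the barrier of $B_{\varrho/4}$ starting at $t_1$, and set
\[
V=W\one_{B_\varrho}-\big(M-\tfrac12(t-t_1)\big)^+-M\Psi\qquad\text{for }t_1<t<t'+\varrho^\al.
\]
In $B_{\varrho/2}$ we have $\partial_tV-LV\le1-\one_{\{W>0\}}$, and the right side vanishes where $V>0$. Moreover, $V\le0$ outside $B_{\varrho/4}$, and $V\le(t-t_1)/2$ everywhere. By comparison, $V\le0$. So \eqref{barrier} gives
\[
W\le CM^2\varrho^{-\al}\le C\ep_2M\le\lambda^2M\qquad\text{in }B_{\varrho/8}\times(t_1+2M,t_1+3M).
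\]
Since $3M\le\varrho^\al/2$, these sets cover $Q_{\lambda\varrho}(z')$ as $t_1$ varies. This completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{DG}]
Rescale so that $r=1$ and $z_0=0$. The hypothesis forces $k\ge\phi(-1)$, because $u=\phi(v)\ge\phi(-1)$. Put
\[
k_j=k+\de(1-2^{-j}),\qquad w_j=(u-k_j)^+,\qquad Y_j=|\{w_j>0\}\cap Q_{1+2^{-j}}|.
\]
The function $G_j(v)=\int_{-1}^v(\phi(s)-k_j)^+ds$ satisfies $\frac{c_1}2w_j^2\le G_j(v)\le2w_j$. Let $\zeta$ be a cutoff between $Q_{1+2^{-j-1}}$ and $Q_{1+2^{-j}}$. We have
\[
\E(u,\zeta^2w_j)\ge\E(\zeta w_j,\zeta w_j)-\frac12\iint w_j(x)w_j(y)(\zeta(x)-\zeta(y))^2K\,dx\,dy.
\]
Since $w_j\le2$, \eqref{chain} yields
\[
\sup_t\int(\zeta w_j)^2dx+\int[\zeta w_j]^2_{\R^n}\,dt\le C4^jY_j.
\]
By the Gagliardo--Nirenberg inequality, $\iint(\zeta w_j)^{2(1+\al/n)}\le C(4^jY_j)^{1+\al/n}$. Therefore
\[
Y_{j+1}\le C^{j+1}\de^{-2(1+\al/n)}Y_j^{1+\al/n},
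\]
and $Y_j\to0$ provided that $Y_0$ is less than a universal power of $\de$.
\end{proof}

\end{document}
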